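\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Exponential stabilization by an arbitrary damping]
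{Exponential stabilization of hyperbolic manifolds by an arbitrary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact hyperbolic manifold of any dimension, every nonzero smooth
damping makes the energy of regular waves decay exponentially. This follows
from a fractal uncertainty principle for boundary sets which may contain
circles, and which also shows that semiclassical measures have full support.
In variable negative curvature, we obtain exponential decay under a pressure
condition on the undamped set, whatever the strength of the damping.
\end{abstract}

\maketitle

\section{Introduction}

How fast does a wave lose its energy when friction acts on only a part of
space? Let $(M,g)$ be a compact connected Riemannian manifold without
boundary, of dimension $d\geq2$. The usual model is
\begin{equation}\label{eq:dwe}
(\partial_t^2-\Delta+2\lambda a\,\partial_t)u=0,\qquad
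(u,\partial_tu)|_{t=0}=\boldsymbol u_0 .
\end{equation}
Throughout, $a\in C^\infty(M)$ is nonnegative and not identically zero, and
$\lambda>0$ is the strength of the damping. One wants to bound the energy
\[
E(u,t)=\tfrac12\big(\|\nabla u(t)\|_{L^2}^2+\|\partial_tu(t)\|_{L^2}^2\big)
\]
in terms of the norm of $\boldsymbol u_0$ in $\cH^s=H^{1+s}(M)\times H^s(M)$.

For $s=0$, exponential decay holds exactly when every geodesic meets
$\{a>0\}$ \cite{RT,BLR,Leb}. For $s>0$ the answer depends on the dynamics. A
single undamped hyperbolic orbit gives the rate $e^{-c\sqrt t}$ \cite{CSVW},
which cannot be improved in general \cite{BC}. In negative curvature,
Schenck \cite{Sch10,Sch11} obtained exponential decay without geometric
control, provided that the undamped set is thin (a closed geodesic, for
instance) and that $\lambda$ is large.

For surfaces both restrictions have since been removed, by Jin \cite{Jin} in
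constant curvature and by Dyatlov, Jin and Nonnenmacher \cite{DJN} for Anosov
flows. These proofs use the fractal uncertainty principle of Bourgain and
Dyatlov \cite{BD}, by the method of Dyatlov and Jin \cite{DJ}. In higher
dimension, Cohen \cite{Coh} proved an uncertainty principle for sets which
are porous along every line. Kim and Miller \cite{KM} deduced that, on a
compact hyperbolic manifold, the support of a semiclassical measure contains
the cosphere bundle of a compact totally geodesic submanifold of dimension at
least two. Such submanifolds are the obstruction to that approach: when the
damping misses one of them, porosity along lines fails.

We show that they are no obstruction to stabilization.

\begin{thm}\label{thm:decay}
Suppose that $M$ has constant curvature $-1$, and let $s>0$. There are
$C,c>0$ such that, for every $\lambda>0$, the solutions of \eqref{eq:dwe}
satisfy
\begin{equation}\label{eq:decay}
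E(u,t)\leq Ce^{-c\min(\lambda,1/\lambda)\,t}\,\|\boldsymbol u_0\|_{\cH^s}^2,
\qquad t\geq0 .
\end{equation}
\end{thm}

Nothing is assumed about the dimension or the undamped set: $a$ may be
supported in an arbitrarily small ball. The order $\min(\lambda,1/\lambda)$
is optimal (Remark \ref{rem:sharp}).

\subsection{Energy decay under a pressure condition}

Suppose for the moment that $M$ has variable negative curvature, and let
$\Phi^t$ be the unit speed geodesic flow. Put
\[
\bar a=\int_0^1a\circ\Phi^t\,dt,\qquad
\cN=\{\rho\in S^*M:\ a(\Phi^t\rho)=0\text{ for all }t\in\R\}.
\]
As in \cite{Sch11}, $J^u$ is the Jacobian of $\Phi^{-1}$ along the weak
unstable bundle. The pressure $\Pr_K(f)$ on a compact invariant set $K$ is
the supremum of $h_{KS}(\mu)+\int f\,d\mu$ over the invariant probability
measures on $K$.

\begin{thm}\label{thm:pressure}
Suppose that $M$ has negative curvature and that
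$\Pr_\cN(\frac12\log J^u)<0$. Then for every $s>0$ there are $C,c>0$ such
that \eqref{eq:decay} holds for all $\lambda>0$.
\end{thm}

Theorem 1 and Corollary 6 of \cite{Sch11} give exponential decay under this
hypothesis for large $\lambda$ only. The existence of a spectral gap for
every $\lambda$ was conjectured by Nonnenmacher \cite{Non} for Anosov flows;
see also the appendix of \cite{Riv}. Theorem \ref{thm:pressure} proves this
conjecture in negative curvature.

\subsection{Porous and avoiding sets}

We return to constant curvature. Put $n=d-1$ and write
$M=\Gamma\backslash\HH^d$, with $\HH^d=\R^n\times(0,\infty)$. For
$y\in\R^n$ and $t\in\R$, let $v(y,t)\in S^*M$ be the projection of the
downward unit vector at $(y,e^{-t})$; we identify vectors and covectors. The
closed $r$-neighbourhood of $X\subset\R^n$ is denoted by $X(r)$. Fix two
nonempty open sets $\cU_1,\cU_2\subset S^*M$.

\begin{defn}
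A set $X\subset\R^n$ is \emph{$(\nu,r)$-porous} if every ball of radius
$r'\geq r/\nu$ contains a point at distance at least $\nu r'$ from $X$. A set
$Y\subset\R^n$ is \emph{avoiding} on an interval $I$ if, for each integer
$k\in I$, there is $j\in\{1,2\}$ such that $v(y,k)\notin\cU_j$ for all
$y\in Y$.
\end{defn}

\subsection{Main result}

For $\chi\in C_c^\infty(\{(x,y)\in\R^{2n}:x\neq y\})$ and small $h>0$, set
\[
B_hf(x)=h^{-n/2}\int|x-y|^{i/h}\chi(x,y)f(y)\,dy,\qquad T=\log(1/h).
\]
All operator norms are taken on $L^2$.

\begin{thm}\label{thm:fup}
Given $\Gamma,\cU_1,\cU_2,\chi$ and $\nu\in(0,1)$, there are $\beta,C>0$ with
the following property. If $h$ is small, $X$ is $(\nu,h^{0.98})$-porous and
$Y$ is avoiding on $[T/2,\,0.98T]$, then
\[
\|1_XB_h1_Y\|\leq Ch^\beta .
\]
\end{thm}

The idea of the proof is as follows. By Ratner's theory, which entered this
subject in \cite{ADM,KM}, $Y$ can only be thick along a line near the
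boundary sphere of one of the lifts of finitely many totally geodesic
submanifolds. Such a sphere is \emph{curved}, and a weighted restriction
estimate gives a gain which is exponential in the time spent near it. The
scales at which $Y$ is thick along lines may therefore be assumed rare.
Cohen's multiplier theorem tolerates a small proportion of such scales.

Besides Theorem \ref{thm:decay}, we obtain the following extension of the
main result of \cite{DJ} to all dimensions. It strengthens that of \cite{KM}.

\begin{cor}\label{cor:control}
Suppose that $M$ has constant curvature $-1$, and that
$b\in C_c^\infty(T^*M)$ does not vanish identically on $S^*M$. Then for small
$h$ and all $u\in H^2(M)$,
\[
\|u\|\leq C\|\Op_h(b)u\|+C\frac{\log(1/h)}h\|(-h^2\Delta-1)u\|.
\]
In particular, every semiclassical measure has support equal to $S^*M$.
\end{cor}

The statement which would contain both Theorems \ref{thm:decay} and
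\ref{thm:pressure} is not proved here.

\medskip\noindent\textbf{Question.} Does \eqref{eq:decay} hold for every $a$
on every negatively curved manifold of dimension $d\geq3$?

\medskip
Our proof of Theorem \ref{thm:fup} needs both the conformality of the flow
and homogeneous dynamics, so it does not answer this question.

\section{Proof of Theorem \ref{thm:fup}}

For Borel sets $\Omega,F\subset\R^n$, put
\[
\Lambda(\Omega,F)=\|1_\Omega\,1_F(D)\|.
\]
This quantity is symmetric. It is monotone, subadditive and translation
invariant in each argument, and $\Lambda(r\Omega,F)=\Lambda(\Omega,rF)$. The
\emph{spectrum} of a function is the support of its Fourier transform.

If $\Omega$ is $(\nu,r)$-porous and $r'\geq r$, then $\Omega(r')$ is
$(\nu/2,r')$-porous. Replacing $r$ by a fixed multiple only changes $\nu$.
Repeated subdivision of cubes shows that, for some
$\gamma_0=\gamma_0(n,\nu)>0$ and every ball $B$ of radius $r'$,
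\begin{equation}\label{eq:density}
|\Omega\cap B|\leq C(r/r')^{\gamma_0}|B|.
\end{equation}

Fix a Schwartz function $\varphi\geq0$ of integral one, positive on the unit
ball, with spectrum in the unit ball. Set
$\Psi_r=1_{\Omega(r)}*r^{-n}\varphi(\cdot/r)$. This function has spectrum in
$B(0,1/r)$, and
\begin{equation}\label{eq:Psi}
c\,1_\Omega\leq\Psi_r\leq\min\Big(1,\frac{Cr}{\dist(\cdot,\Omega)}\Big),
\qquad|\partial^\alpha\Psi_r|\leq C_\alpha r^{-|\alpha|}.
\end{equation}

The first lemma is a form of the induction on scales of \cite{BD}.

\begin{lem}
For all $r>0$, with $C$ depending only on $n$,
\begin{align}
\Lambda(\Omega,F)&\leq C\,\Lambda(\Omega(r),F)\,\Lambda(\Omega,F(1/r)),
\label{eq:submult}\\
\Lambda(\Omega,F)&\leq C\sup_y\Lambda\big(\Omega(r),F\cap B(y,1/r)\big).
\label{eq:local}
\end{align}
\end{lem}

\begin{proof}
Since $\Psi_r$ is an average of translates of $1_{\Omega(r)}$, we have
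$\|\Psi_r1_F(D)\|\leq\Lambda(\Omega(r),F)$ for every $F$. Let
$f=1_F(D)f$. Then $\|1_\Omega f\|\leq C\|1_\Omega\Psi_rf\|$, and $\Psi_rf$
has spectrum in $F(1/r)$. This gives \eqref{eq:submult}. For
\eqref{eq:local}, write $f=\sum1_Q(D)f$ over a grid of cubes of diameter
$1/r$. The spectra of the functions $\Psi_r1_Q(D)f$ have bounded overlap.
\end{proof}

\subsection{The exceptional spheres}

All the dynamics is contained in the next lemma, which is proved in Appendix
\ref{app}. Affine subspaces count as spheres of infinite radius.

\begin{lem}\label{lem:dyn}
There is a family $\cS$ of round spheres in $\R^n$, of dimensions between $1$
and $n-1$, with the following properties.
\begin{enumerate}
\item[(i)] For each $A\geq1$, at most $C_A$ spheres of $\cS$ have radius at
least $r/A$ and meet $B(y,Ar)$, whatever $y$ and $r$. Every M\"obius image of
$\cS$ satisfies the same bound.
\item[(ii)] Let $\cB_t^\ell$ be the set of points within $e^{-t-\ell}$ of a
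sphere of $\cS$ of radius at least $e^{-t+\ell}$. Given $\eta,\ell>0$, there
are $\theta_0,J>0$ such that, if $t\in\mathbb Z$, $Y$ is avoiding on
$[t,t+J]$, $y\notin\cB_t^\ell$ and $|\omega|=1$, then
\[
\big|\{u\in[-3,3]:\ y+ue^{-t}\omega\in Y(\theta_0e^{-t})\}\big|\leq\eta .
\]
\end{enumerate}
\end{lem}

From now on, ``sphere'' means a member of $\cS$. There are none if $n=1$. To
exploit their curvature we use an inequality of Carbery, Iliopoulou and Wang
\cite[Theorem 1.2]{CIW}. For $n\geq2$, $R\geq1$, $w\geq0$ and
$g\in L^2(\mathbb S^{n-1})$,
\begin{equation}\label{eq:ciw}
\int_{B(0,R)}|\widehat{g\,d\sigma}|^2w\leq C_\eps R^\eps
\sup_{\mathcal T}\Big(\int_{\mathcal T}w^{\frac{n+1}2}\Big)^{\frac2{n+1}}
\|g\|^2,
\end{equation}
where $\mathcal T$ runs over the tubes of length $R$ and width $R^{1/2}$.

\begin{lem}\label{lem:sphere}
Let $0<\delta\leq r_1\leq r_2<\infty$. Let $F$ be the $\delta$-neighbourhood
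of the union of the spheres with radius in $[r_1,r_2]$, and let $\Omega$ be
$(\nu,1/r_1)$-porous. Then, with $\gamma=\gamma(n,\nu)>0$, for every
$\eps>0$,
\[
\Lambda(\Omega,F)\leq C_\eps(r_2/\delta)^\eps(r_2\delta/r_1^2)^\gamma .
\]
The same holds uniformly for all M\"obius images of $\cS$.
\end{lem}

\begin{proof}
By \eqref{eq:local} and Lemma \ref{lem:dyn}(i), it suffices to treat one
sphere, of radius $r$ say, with $\Omega(1/r_1)$ in place of $\Omega$. We may
enlarge it to a hypersphere of the same radius. Put $R=r/\delta$; the claim
is trivial if $R\leq4$. After translation and rescaling, $F$ is the
$1/R$-neighbourhood of the unit sphere. By \eqref{eq:density}, the rescaled
set $\Omega'=r\,\Omega(1/r_1)$ has density at most
\[
w_0=C(r\delta/r_1^2)^{\gamma_0/2}
\]
in every ball of radius $R^{1/2}$. Hence
$|\Omega'\cap\mathcal T|\leq CR^{(n+1)/2}w_0$ for every tube.

Let $f$ have spectrum in the $2/R$-neighbourhood of the unit sphere, and
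write its Fourier integral in polar coordinates. The Cauchy--Schwarz
inequality in the radial variable gives a factor $C/R$. Applying
\eqref{eq:ciw} to each radius, we get, on every ball $B$ of radius $R$,
\[
\|f\|^2_{L^2(\Omega'\cap B)}\leq C_\eps R^\eps w_0^{2/(n+1)}\|f\|^2 .
\]
For $f$ with spectrum in $F$, apply this to $\varphi((x-x_B)/R)f(x)$, and sum
over a cover of $\R^n$ by balls $B=B(x_B,R)$ with bounded overlap.
\end{proof}

Let $\cS_{k,l}$ be the $e^{-l}$-neighbourhood of the union of the spheres
with radius in $[e^{-k-1},e^{-k}]$. If $l\geq k+1$ and $\Omega$ is
$(\nu,e^k)$-porous, the lemma gives
\begin{equation}\label{eq:exc}
\Lambda(\Omega,\cS_{k,l})\leq Ce^{-c(l-k)}.
\end{equation}

\subsection{Unique continuation with a few bad scales}

We recall Cohen's multiplier theorem \cite[Theorem 1.4]{Coh}. Let
$W:\R^n\to(-\infty,0]$ vanish for $|\xi|\leq2$, and suppose that
\begin{equation}\label{eq:bm}
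\begin{gathered}
|\partial^\alpha W(\xi)|\leq C_0\langle\xi\rangle^{1-|\alpha|}
\quad(|\alpha|\leq3),\\
\int_0^\infty\Big(\sup_{|\xi|=r}\int_{1/2}^2|W(u\xi)|\,du\Big)
\frac{dr}{1+r^2}\leq C_0 .
\end{gathered}
\end{equation}
Then for each $\sigma>0$ there is $m_0\in L^2$, with spectrum in
$B(0,\sigma)$, such that $|m_0|\geq1/2$ on $B(0,c)$ and $|m_0|\leq Ce^{cW}$
everywhere. Here $c,C>0$ depend only on $n,\sigma,C_0$.

The next proof follows the scheme of \cite{BD,HS,Coh}. The new point is that
no assumption is made on a proportion $\eta$ of the scales.

\begin{lem}\label{lem:uc}
For each $\nu\in(0,1)$ there are $\eta,r_0\in(0,1)$ such that, for every
$\eps>0$ and all sufficiently small $\theta>0$, the following holds with
$K=\lceil1/(\eta\theta^3)\rceil$ and a constant $C_*=C_*(n,\nu,\eps,\theta)$.

Let $F,\cG,H\subset\R^n$. Suppose that each unit ball contains the centre of
a ball of radius $\nu$ lying in $H$. Suppose that each $y\in\cG$ satisfies
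\begin{equation}\label{eq:thin}
\sup_{|\omega|=1}\big|\{u\in[-3,3]:\ y+ue^k\omega\in F(\theta e^k)\}\big|
\leq\eta
\end{equation}
for all but at most $\eta K$ integers $k\in[1,K]$. Then every $f\in L^2$ with
spectrum in $F$ satisfies
\[
\|1_{\cG(r_0)}(D)f\|\leq C_*\|1_Hf\|+\eps\|f\|.
\]
\end{lem}

\begin{proof}
In this proof $c,C,C_1,C_N$ do not depend on $\eta$ or $\theta$. Assume
$\theta\leq1/4$. Fix $y\in\cG$; after a modulation, $y=0$.

\emph{The multiplier.} For $1\leq k\leq K$, choose $\phi_k$ with values in
$[0,1]$, equal to $1$ on $F\cap\{e^k\leq|\xi|\leq e^{k+1}\}$, supported in
the $\theta e^k$-neighbourhood of this set, and with
$|\partial^\alpha\phi_k|\leq C_\alpha(\theta e^k)^{-|\alpha|}$. Let
$R=e^{K+1}$, and let $\phi:\R^n\to[0,1]$ be a fixed smooth function, equal to
$0$ for $|\xi|\leq1/2$ and to $1$ for $|\xi|\geq1$. Put
\[
W=-\theta^3\Big(\sum_{k=1}^Ke^k\phi_k+R\,\phi(\cdot/R)\Big).
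\]
This vanishes for $|\xi|\leq2$ and satisfies the derivative bounds in
\eqref{eq:bm}. The $k$-th term contributes at most $C\theta^3\eta$ to the
integral in \eqref{eq:bm} if \eqref{eq:thin} holds, and at most $C\theta^3$
otherwise. The last term contributes at most $C\theta^3$. The total is at
most $C\theta^3(2\eta K+1)$, so \eqref{eq:bm} holds with $C_0=C_0(n)$.

Take $\sigma=\nu/4$, and multiply $m_0$ by a fixed Schwartz function with
spectrum in $B(0,\nu/4)$ which is nonzero at the origin. We obtain a function
$m$ such that the convolution kernel of $m(D)$ is supported in $B(0,\nu/2)$,
and $|m|\geq c$ on a ball $B(0,2r_0)$ with $r_0=r_0(n,\nu)$. Moreover, with
$\vartheta=c\theta^3$,
\[
|m(\xi)|\leq C_N\langle\xi\rangle^{-N}\ \text{ on }\R^n,\qquad
|m(\xi)|\leq C_N\langle\xi\rangle^{-N}e^{-\vartheta\min(|\xi|,R)}\
\text{ on }F.
\]

\emph{Propagation of smallness.} Write $m(D)f=g+g'$, where
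$g=1_{B(0,R)}(D)m(D)f$. Set
\[
\mathsf a_y^2=\int\langle\xi-y\rangle^{-n-1}|\widehat{1_Hf}|^2\,d\xi,\qquad
\mathsf b_y^2=\int\langle\xi-y\rangle^{-n-1}|\hat f|^2\,d\xi .
\]
For each unit lattice cube $Q$, choose $B(x_Q,\nu)\subset H$ with $x_Q$
within distance $1$ of the centre of $Q$. Put
\[
m_Q=\sup_{B(x_Q,\nu/2)}|g|,\qquad
M_Q=\sup_{|x-x_Q|\leq n+2,\ |x'|\leq\vartheta/2n}|g(x+ix')| .
\]
On $B(x_Q,\nu/2)$ we have $g=m(D)(1_Hf)-g'$. Sobolev's inequality gives
\[
\sum_Qm_Q^2\leq C\|m(D)(1_Hf)\|_{H^n}^2+C\|g'\|_{H^n}^2
\leq C(\mathsf a_y^2+e^{-2\vartheta R}\mathsf b_y^2).
\]
Also $\|\partial^\alpha g\|_{H^n}\leq C|\alpha|!\,\vartheta^{-|\alpha|}
\mathsf b_y$. Taylor's formula and Sobolev's inequality then give
$\sum M_Q^2\leq C\mathsf b_y^2$.

Let $x\in Q$, and write $x=x_Q+u\omega$ with $|\omega|=1$ and
$0\leq u\leq n+1$. Consider $z\mapsto g(x_Q+z\omega)$ on the rectangle
$|\Re z|<n+2$, $|\Im z|<\vartheta/2n$. A Harnack chain of $O(1/\vartheta)$
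discs shows that the harmonic measure of the slit $[-\nu/2,\nu/2]$, seen from
$u$, is at least
\[
\kappa=e^{-C_1/\theta^3},\qquad C_1\geq1 .
\]
By the two-constants theorem, $|g(x)|\leq m_Q^\kappa M_Q^{1-\kappa}$.
H\"older's inequality now yields
\[
\|1_{B(y,2r_0)}(D)f\|^2\leq C\|g\|^2\leq
C(\mathsf a_y^2+e^{-2\vartheta R}\mathsf b_y^2)^\kappa
\,\mathsf b_y^{2-2\kappa}.
\]

\emph{Conclusion.} Sum over a maximal $r_0$-separated subset of $\cG$, using
H\"older's inequality again:
\[
\|1_{\cG(r_0)}(D)f\|\leq C\|1_Hf\|^\kappa\|f\|^{1-\kappa}
+Ce^{-\kappa\vartheta R}\|f\|.
\]
Choose $\eta=1/(2C_1)$. Then
$\kappa\vartheta R\geq c\theta^3e^{C_1/\theta^3}$, which tends to infinity as
$\theta\to0$. Young's inequality finishes the proof.
\end{proof}

\subsection{Blocks of scales}

We now combine the two mechanisms on a block of $L$ consecutive scales. The
bad scales depend on the frequency, and splitting the frequencies accordingly
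would cost too much. We average over the scales instead.

\begin{lem}\label{lem:block}
Given $\nu,\delta\in(0,1)$, the following holds for every sufficiently large
even integer $L$. Let $s\in\mathbb Z$, let $\Omega$ be $(\nu,e^s)$-porous,
and let $F$ be avoiding on $[s,s+2L]$. Suppose that no point of $F$ is within
$e^{-s-L/2}$ of a sphere of radius greater than $e^{-s}$. Then
\[
\Lambda\big(\Omega,F(2e^{-s-L})\big)\leq\delta .
\]
\end{lem}

\begin{proof}
Write $\tilde F=F(2e^{-s-L})$, and take $\eta,r_0$ from Lemma \ref{lem:uc}
applied with $\nu/2$.

Let $\ell\geq2$ and $t\in[s+L/2,\,s+L-\ell]$ be integers. A sphere within
$e^{-t-\ell}$ of a point of $\tilde F$ is within
$3e^{-t-\ell}\leq e^{-s-L/2}$ of $F$, so its radius is at most $e^{-s}$. Thus
$\tilde F\cap\cB_t^\ell$ is covered by the sets $\cS_{k,t+\ell}$ with
$s\leq k\leq t-\ell$. By \eqref{eq:exc}, we can fix $\ell$, independently of
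$L$, so that
\begin{equation}\label{eq:bad}
\Lambda(\Omega,\tilde F\cap\cB_t^\ell)\leq Ce^{-2c\ell}\leq\delta\eta/2 .
\end{equation}
Lemma \ref{lem:dyn}(ii) now provides $\theta_0$ and $J$. Let $\eps>0$ be
small, and take $\theta\leq\theta_0/2$, $K$ and $C_*$ as in Lemma
\ref{lem:uc}. Let $P,m$ be large integers with $3e^{-P/2}\leq\theta$. For
$1\leq j\leq m$, put
\[
t_j=s+L/2+K+jP,\qquad r_j=e^{t_j+P/2},\qquad\psi_j=\Psi_{r_j}.
\]
We choose $L$ last, so that $L\geq J$, $e^{L/2}\geq1/\nu$ and
$t_m+P\leq s+L-\ell$.

Let $\cG_j$ be the set of points which belong to at most $\eta K$ of the sets
$\cB_t^\ell$ with $t_j-K\leq t<t_j$. Let
\[
F_j=\tilde F(1/r_j),\qquad
H_j=\{x:\dist(x,\Omega)\geq\nu e^{t_j}/2\}.
\]
For $t\leq t_j$ we have $F_j(\theta e^{-t})\subset F(\theta_0e^{-t})$. By
Lemma \ref{lem:dyn}(ii) and the porosity of $\Omega$, Lemma \ref{lem:uc}
therefore applies to $F_j,\cG_j,H_j$ after rescaling by $e^{t_j}$.

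Choose $p_j$ with values in $[0,1]$, equal to $1$ on $\cG_j$, supported in
$\cG_j(r_0e^{-t_j})$, and with
$|\partial^\alpha p_j|\leq C_\alpha e^{|\alpha|t_j}$. By \eqref{eq:Psi} and
the semiclassical calculus with parameter $e^{-P/2}$, we have
$\|[\psi_j,p_j(D)]\|\leq Ce^{-P/2}$. If $f$ has spectrum in $\tilde F$, then
$\psi_jf$ has spectrum in $F_j$. Hence
\begin{equation}\label{eq:good}
\begin{split}
\|1_\Omega p_j(D)f\|&\leq C\|p_j(D)\psi_jf\|+Ce^{-P/2}\|f\|\\
&\leq CC_*\|1_{H_j}\psi_jf\|+C(\eps+e^{-P/2})\|f\|,
\end{split}
\end{equation}
where $C$ depends only on $n$ and $\nu$.

If $x\in H_{j'}$ and $j<j'$, then \eqref{eq:Psi} gives
$\psi_j(x)\leq Ce^{-(j'-j-1/2)P}$. Taking for $j'$ the largest index with
$x\in H_{j'}$, we see that $\sum_j1_{H_j}\psi_j^2\leq C$. Consequently
\begin{equation}\label{eq:holes}
\frac1m\sum_{j=1}^m\|1_{H_j}\psi_jf\|\leq Cm^{-1/2}\|f\|.
\end{equation}

Finally, by the definition of $\cG_j$,
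\[
q=\frac1m\sum_{j=1}^m\Big(p_j+\frac1{\eta K}
\sum_{t=t_j-K}^{t_j-1}1_{\cB_t^\ell}\Big)\geq1 .
\]
Every $g$ with spectrum in $\tilde F$ can thus be written $g=q(D)f$, where
$f$ has spectrum in $\tilde F$ and $\|f\|\leq\|g\|$. From \eqref{eq:bad},
\eqref{eq:good} and \eqref{eq:holes},
\[
\Lambda(\Omega,\tilde F)\leq\delta/2+C(\eps+e^{-P/2}+C_*m^{-1/2}).
\]
It remains to choose $\eps$ small, and then $P$ and $m$ large.
\end{proof}

\begin{lem}\label{lem:linear}
Let $\Omega$ be $(\nu,h^{-0.6})$-porous, and let $Y_0$ be avoiding on
$[T/2,\,0.98T]$. Suppose that no point of $Y_0$ is within $h^{0.9}$ of a
sphere of radius at least $h^{0.8}$. Then $\Lambda(\Omega,Y_0)\leq Ch^\beta$,
where $\beta,C>0$ depend only on $\Gamma,\cU_1,\cU_2,\nu$.
\end{lem}

\begin{proof}
Let $C_2\geq1$ be the constant in \eqref{eq:submult}, and put
$\delta=1/(2eC_2)$. Fix $L$ as in Lemma \ref{lem:block} applied with $\nu/2$;
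we shall increase it once more below. We may assume $h$ small.

To each $y\in Y_0$ we attach a decreasing sequence $s_0>\dots>s_m$ of
multiples of $L$, starting from $s_0=L\lfloor0.95T/L\rfloor$. Given $s_j$,
put $s=s_j-L$, and stop if $s<0.9T$. Otherwise there are two cases.
\begin{itemize}
\item If no sphere of radius greater than $e^{-s}$ is within $e^{-s-L/2}$ of
$y$, put $s_{j+1}=s$.
\item If there are such spheres, their radii are less than $h^{0.8}$. Define
$s_{j+1}$ by requiring that the largest radius lie in
$(e^{-s_{j+1}-L},e^{-s_{j+1}}]$. Then $0.8T-L\leq s_{j+1}\leq s_j-2L$.
\end{itemize}
At the end, $s_0-s_m\geq0.05T-2L$.

Let $F$ be the set of points with a given sequence. Applying
\eqref{eq:submult} with $r=e^{s_1},\dots,e^{s_m}$ in turn, we get
\[
\Lambda(\Omega,F)\leq\prod_{j=0}^{m-1}C_2\,\Lambda_j,\qquad
\Lambda_j=\Lambda\big(\Omega(e^{s_{j+1}}),F(2e^{-s_j})\big).
\]
The set $\Omega(e^{s_{j+1}})$ is $(\nu/2,e^{s_{j+1}})$-porous. Write
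$s_j-s_{j+1}=iL$. If $i=1$, then $\Lambda_j\leq\delta$ by Lemma
\ref{lem:block}. If $i\geq2$, then $F(2e^{-s_j})$ is covered by the sets
$\cS_{k,l}$ with $l=s_j-L/2-1$ and $s_{j+1}\leq k<s_{j+1}+L$. For these,
$l-k\geq(i-3/2)L\geq iL/4$. By \eqref{eq:exc},
$\Lambda_j\leq Ce^{-ciL/4}\leq\delta^i$ if $L$ is large enough.

At most $2^p$ sequences have $s_0-s_m=pL$. Therefore
\[
\Lambda(\Omega,Y_0)\leq\sum_{p\geq0.05T/L-2}(2C_2\delta)^p\leq Ch^{0.05/L}.
\qedhere
\]
\end{proof}

\subsection{End of the proof}

By a partition of unity, we may assume that $\chi$ is supported in a product
$K_1\times K_2$ of disjoint closed balls, and that $X\subset K_1$ and
$Y\subset K_2$. Let $\iota_z(x)=(x-z)/|x-z|^2$. This M\"obius map is
bi-Lipschitz near $K_1$, uniformly in $z\in K_2$, and conversely. The phase
is linearized as in \cite[Section 4]{BD}.

\begin{lem}
For arbitrary Borel sets $X\subset K_1$ and $Y\subset K_2$,
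\begin{align}
\|1_XB_h1_Y\|&\leq C\sup_{z\in Y}
\Lambda\big(h^{-1}\iota_z(X(h^{0.4})),\,Y\cap B(z,h^{0.55})\big)
+O(h^\infty),\label{eq:lin1}\\
\|1_XB_h1_Y\|&\leq C\sup_{z\in X}
\Lambda\big(h^{-1}X,\,\iota_z(Y(h^{0.4}))\big)+O(h^\infty).\label{eq:lin2}
\end{align}
\end{lem}

\begin{proof}
Take $\psi$ equal to $1$ on $X$ and supported in $X(h^{0.4})$, with
$|\partial^\alpha\psi|\leq C_\alpha h^{-0.4|\alpha|}$. The kernel of
$(\psi B_h)^*\psi B_h$ at $(y,y')$ is an integral in $x$ with phase
$\log|x-y'|-\log|x-y|$. The gradient of this phase has size comparable to
$|y-y'|$, and its higher derivatives are $O(|y-y'|)$. Each integration by
parts gains $h^{0.6}/|y-y'|$, so the kernel is $O(h^\infty)$ for
$|y-y'|\geq ch^{0.55}$. Thus, up to a constant factor and an error
$O(h^\infty)$, we may replace $Y$ by $Y\cap B(z,h^{0.55})$ for some $z\in Y$.

On this ball,
\[
\log|x-y|=\log|x-z|-\iota_z(x)\cdot(y-z)+O(|y-z|^2).
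\]
The remainder is $O(h^{1.1})$. We absorb it in the amplitude, which then has
bounded derivatives of all orders in the variable $(y-z)/h^{0.55}$. Expand
the amplitude in a Fourier series in this variable. The coefficients are
functions of $x$ which decay rapidly and uniformly. The change of variables
$x\mapsto\iota_z(x)/h$ reduces each term to a Fourier transform, and
\eqref{eq:lin1} follows. Exchanging $x$ and $y$ gives \eqref{eq:lin2}, by the
symmetry and scaling of $\Lambda$.
\end{proof}

Let now $X,Y$ be as in Theorem \ref{thm:fup}. The sets
$\Omega=h^{-1}\iota_z(X(h^{0.4}))$ in \eqref{eq:lin1} are
$(\nu',h^{-0.6})$-porous, with $\nu'$ independent of $z$ and $h$. Lemma
\ref{lem:linear} therefore disposes of the points of $Y$ which are not within
$h^{0.9}$ of a sphere of radius at least $h^{0.8}$. We divide the other
points according to the radius of the sphere. Put
$c_0=\dist(K_1,K_2)/10$.

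\smallskip
\emph{Radii in $[h^{0.8},h^{0.35}]$.} We use \eqref{eq:lin1}. The radii up to
$h^{0.6}$ are covered by $O(T)$ sets $\cS_{k,0.9T}$ with
$0.6T\leq k\leq0.8T$, to which \eqref{eq:exc} applies. For the others we use
Lemma \ref{lem:sphere} with $r_1=h^{0.6}$, $r_2=h^{0.35}$ and
$\delta=h^{0.9}$, so that $r_2\delta/r_1^2=h^{0.05}$. Both give a positive
power of $h$.

\smallskip
\emph{Larger spheres, far from $X$.} Let $X'\subset X$. Let $Y'\subset K_2$
lie within $h^{0.9}$ of a collection of spheres of radius at least
$h^{0.35}$, all at distance at least $h^{0.2}$ from $X'$. We claim that
$\|1_{X'}B_h1_{Y'}\|\leq Ch^\beta$.

Discard the spheres which are not within $h^{0.9}$ of $Y'$. For $z\in X'$,
the images of the others under $\iota_z$ have radii in
$[ch^{0.35},h^{-0.2}]$, and $\iota_z(Y'(h^{0.4}))$ lies within $Ch^{0.4}$ of
them. The set $h^{-1}X'$ is $(\nu,h^{-0.02})$-porous. We use \eqref{eq:lin2}
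and the family $\iota_z(\cS)$. Radii up to $h^{0.02}$ are handled by
\eqref{eq:exc}, with $l-k\geq0.05T-C$. The others are handled by Lemma
\ref{lem:sphere} with $r_1=h^{0.02}$, $r_2=h^{-0.2}$ and $\delta=Ch^{0.4}$,
so that $r_2\delta/r_1^2=Ch^{0.16}$. This proves the claim.

Taking $X'=X$, we settle all radii in $[h^{0.35},c_0]$. By Lemma
\ref{lem:dyn}(i), there remain a bounded number of spheres $S$, of radius at
least $c_0$. For each of them, the claim applies to
$X'=X\setminus S(h^{0.2})$ and $Y'=Y\cap S(h^{0.9})$.

\smallskip
\emph{Both sets near the same large sphere.} We are left with
$X''=X\cap S(h^{0.2})$ and $Y'=Y\cap S(h^{0.9})$. Enlarge $S$ to a
hypersphere, or hyperplane, of the same radius. Given $z\in Y'$, choose
$z'\in S$ with $|z-z'|\leq h^{0.9}$. Then $\iota_{z'}(S)$ is a hyperplane
parallel to $T_{z'}S$, and $\iota_z(X''(h^{0.4}))$ lies within $Ch^{0.2}$ of
it. The set $Y'\cap B(z,h^{0.55})$ lies within $Ch^{0.9}$ of the tangent
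hyperplane at $z'$. The two sets in \eqref{eq:lin1} are thus contained in
parallel slabs, of widths $Ch^{-0.8}$ and $Ch^{0.9}$. The Hilbert--Schmidt
bound in the normal variable gives $\Lambda\leq Ch^{0.05}$. This completes
the proof of Theorem \ref{thm:fup}.\qed

\section{Application to the damped wave equation}

\subsection{The strength of the damping}

We first show that it is enough to treat large $\lambda$.

\begin{prop}\label{prop:strength}
Let $M$ be any compact manifold and $s>0$. Suppose that, for each $\lambda$
in a nontrivial compact interval $I\subset(0,\infty)$, the solutions of
\eqref{eq:dwe} satisfy
$E(u,t)\leq C_\lambda e^{-c_\lambda t}\|\boldsymbol u_0\|^2_{\cH^s}$ with
$c_\lambda>0$. Then \eqref{eq:decay} holds for all $\lambda>0$, with
constants independent of $\lambda$.
\end{prop}

\begin{proof}
Let $u_z$ solve \eqref{eq:dwe} with $\lambda$ replaced by $z\in\mathbb C$,
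for data in the unit ball of $\cH^s$. By Duhamel's expansion,
$z\mapsto(\nabla u_z(t),\partial_tu_z(t))$ is an entire function with values
in $L^2$. Hence $\log E(u_z,t)$ is subharmonic in $z$. Since
\begin{equation}\label{eq:dissip}
\frac d{dt}E(u_z,t)=-2\Re z\int_Ma\,|\partial_tu_z|^2,
\end{equation}
this function is at most $0$ on the half-plane $\Re z\geq0$.

Let $I_k$ be the set of $\lambda\in I$ such that
$E(u_\lambda,t)\leq ke^{-t/k}$ for all $t\geq0$ and all data in the unit
ball. These sets are closed and cover $I$. By Baire's theorem, some $I_k$
contains a nontrivial compact interval $I'$. Let $\omega(z)$ be the harmonic
measure of $I'$ in the half-plane slit along $I'$, with $\omega=1$ on $I'$.
The two-constants theorem gives
\[
E(u_\lambda,t)\leq(ke^{-t/k})^{\omega(\lambda)}\leq ke^{-\omega(\lambda)t/k}.
\]
Let $\lambda_*$ be the midpoint of $I'$. On a small closed disc around
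$\lambda_*$ we have $\omega\geq c$. Outside it, the maximum principle gives
$\omega(z)\geq c\log|(z+\lambda_*)/(z-\lambda_*)|$. Hence
$\omega(\lambda)\geq c\min(\lambda,1/\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
We may assume $\cN\neq\emptyset$, since otherwise geometric control holds and
Proposition \ref{prop:strength} applies at once. The minimizing set of
\cite{Sch11} is contained in $\cN$. By \cite[Theorem 5]{Sch11}, the pressure
$\Pr_{S^*M}(-\lambda\bar a+\frac12\log J^u)$ is therefore negative for some
$\lambda$, and by monotonicity for all larger $\lambda$. Negativity of this
pressure implies exponential decay for every $s>0$ (\cite{Sch10}; see
\cite[Section 1.2]{Sch11}). Now apply Proposition \ref{prop:strength}.
\end{proof}

\begin{rem}\label{rem:sharp}
By \eqref{eq:dissip}, $E(u,t)\geq e^{-4\lambda\|a\|_\infty t}E(u,0)$, so the
rate is at most $C\lambda$. For large $\lambda$, consider the second
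eigenvalue of $-\Delta+\mu^2-2\lambda\mu a$. It is positive at $\mu=0$. By
the min--max principle it is negative at $\mu=C/\lambda$, for a suitable $C$.
So \eqref{eq:dwe} has a nonzero smooth solution $e^{-\mu t}v$ with
$0<\mu<C/\lambda$. The order $\min(\lambda,1/\lambda)$ is therefore optimal
at both ends.
\end{rem}

\subsection{Products of propagated operators}

From now on $M$ has curvature $-1$. Put $U=e^{-i\sqrt{-\Delta}}$ and
$N=2\lceil0.99T\rceil$. Functions on $S^*M$, and the flow $\Phi^t$, are
extended homogeneously to $T^*M\setminus0$. The passage from Theorem
\ref{thm:fup} to the next estimate is that of \cite[Section 5]{DJ} and
\cite[Section 6]{KM}.

\begin{prop}\label{prop:words}
Given nonempty open sets $\cU_1,\cU_2\subset S^*M$, there is $\beta\in(0,1)$
with the following property. Let $b_1,b_2\in C_c^\infty(\{1/2<|\xi|<2\})$
take values in $[0,1]$, with $b_j=0$ on the cone over $\cU_j$. Put
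$A_j=\Op_h(b_j)$. Then, uniformly in $w\in\{1,2\}^N$,
\[
\|UA_{w_N}\cdots UA_{w_1}\|\leq Ch^\beta .
\]
Here $C$ may depend on $b_1,b_2$, but $\beta$ does not.
\end{prop}

\begin{proof}
Index the letters by $-N/2\leq k<N/2$. Up to unitary factors, the product is
$A_+A_-$, where $A_+$ and $A_-$ are the ordered products of the operators
$U^{-k}A_{w_k}U^k$ over $k\geq0$ and over $k<0$. Let $b_\pm$ be the
corresponding products of the functions $b_{w_k}\circ\Phi^k$. Let $L_+$ and
$L_-$ be the weak stable and weak unstable foliations. We use three known
facts. They come from \cite[Sections 3 and 4]{DZ} and \cite[Appendix A]{DJ},
and are collected for arbitrary dimension in \cite{KM}.
\begin{enumerate}
\item[(a)] For every $\eps>0$, derivatives of $b_\pm$ cost $h^{-\eps}$ along
$L_\pm$ and $h^{-0.99-\eps}$ in general. Such symbols have a quantization
$\Op_h^{L_\pm}$ which is bounded on $L^2$, and
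$A_\pm=\Op_h^{L_\pm}(b_\pm)+O(h^{1/200})$.
\item[(b)] There are exact symplectomorphisms
$\varkappa_\pm:T^*\HH^d\setminus0\to T^*(\R^+\times\mathbb S^n)$ sending
$L_\pm$ to the vertical foliation \cite[Lemma 4.7]{DZ}. The base point of
$\varkappa_\pm(x,\xi)$ consists of $|\xi|$ and the endpoint of the geodesic
as $t\to\pm\infty$. Microlocal conjugation by Fourier integral operators
quantizing $\varkappa_\pm$ turns $\Op_h^{L_\pm}(b)$, modulo $O(h^\infty)$,
into the standard quantization of a symbol of the same type, supported in
$\varkappa_\pm(\supp b)$.
\item[(c)] Modulo $O(h^\infty)$, a compactly microlocalized Fourier integral
operator associated with $\varkappa_+\circ\varkappa_-^{-1}$ equals
$A\tilde B$. Here $A$ is a compactly microlocalized pseudodifferential
operator, and
\[
\tilde Bf(r,x)=h^{-n/2}\int_{\mathbb S^n}
\Big|\frac{x-y}2\Big|^{\pm2ir/h}\chi(x,y)f(r,y)\,dy,
\]
with $\chi$ smooth and supported off the diagonal \cite[Lemma 4.9]{DZ}. The
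sign plays no role.
\end{enumerate}

By a microlocal partition of unity, it suffices to estimate
$\Op_h^{L_+}(b_+)\,Q\,\Op_h^{L_-}(b_-)$, where $Q$ is microlocalized in a
small set $V$, which we lift to $T^*\HH^d$. Conjugate the left factors by
$\varkappa_+$ and the right factor by $\varkappa_-$, using operators
microlocalized in $V$. Between them appears an operator of the type described
in (c). The two conjugated operators and $A$ have kernels which are
$O(h^\infty)$ at distance at least $h^{0.99}$ from the diagonal, because
fibre derivatives of their symbols cost only $h^{-\eps}$.

Choose half-space coordinates in which the endpoints of the geodesics through
$V$ stay in a bounded set. Stereographic projection multiplies $|x-y|$ by a
function of $x$ and a function of $y$, which only contributes unimodular
factors. After modifying $\chi$, we obtain
\[
\|\Op_h^{L_+}(b_+)\,Q\,\Op_h^{L_-}(b_-)\|\leq
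C\sup_{1/4\leq r\leq4}\|1_XB_{h/2r}1_Y\|+O(h^\infty).
\]
Here $X$ is the $Ch^{0.99}$-neighbourhood of the forward endpoints of
$V\cap\supp b_+$, and $Y$ that of the backward endpoints of
$V\cap\supp b_-$.

Fix nonempty open sets $\cU_j'\Subset\cU_j$. If $\rho\in V$ has backward
endpoint $y$, the reversed direction of $\Phi^{-t}\rho$ is within $Ce^{-t}$
of $v(y,t+\tau(\rho))$, for a continuous function $\tau$. After a dilation of
the coordinates, $\tau$ is as small as we wish when $V$ is small. Moving $y$
by $Ch^{0.99}$ moves $v(y,k)$ by $o(1)$ if $k\leq0.985T$. So $Y$ is avoiding
on $[k_0,0.985T]$ for the reversed sets $-\cU_1',-\cU_2'$, with $k_0$ fixed.
In the same way, a fixed dilate of $X$ is avoiding on $[k_0,0.985T]$ for
$\cU_1',\cU_2'$. It is therefore $(\nu,h^{0.985})$-porous, by Lemma
\ref{lem:porous} below. Theorem \ref{thm:fup} now applies. The sets $V$, the
cutoffs $\chi$ and the number $\nu$ were chosen independently of $b_1,b_2$,
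and hence so is $\beta$.
\end{proof}

Expanding the product and using $N\leq2T$, we deduce that
\begin{equation}\label{eq:power}
\big\|\big(U(A_1+zA_2)\big)^N\big\|\leq Ch^\beta(1+|z|)^N\leq Ch^{\beta/2}
\qquad\text{for }|z|\leq\beta/4 .
\end{equation}
Below, $\psi\in C_c^\infty((1/2,2);[0,1])$ is equal to $1$ near $1$, and
$P=h\sqrt{-\Delta}$.

\subsection{Proof of Theorem \ref{thm:decay}}

Choose $c_1>0$ and $\zeta\in C^\infty(S^*M;[0,1])$, supported in
$\{\bar a\geq c_1\}$, equal to $1$ on a nonempty open set $\cU_1$ and to $0$
on a nonempty open set $\cU_2$. Take $\beta$ from Proposition
\ref{prop:words}. Fix any $\lambda$ so large that
$z=e^{-\lambda c_1}\leq\beta/4$. Write
\[
b=\psi(|\xi|)e^{-\lambda\bar a}=b_1+zb_2,\qquad
b_1=(1-\zeta)b,\quad b_2=z^{-1}\zeta b,
\]
and put $A=\Op_h(b)$. Then $\|(UA)^N\|\leq Ch^{\beta/2}$ by
\eqref{eq:power}, and $\|A\|\leq1+Ch$ by the sharp G\aa rding inequality.

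\emph{A resolvent estimate.} Let $\tau=h^{-1}+i\mu$ with $|\mu|\leq\beta/8$,
and suppose that
\begin{equation}\label{eq:stat}
(-\Delta-2i\tau\lambda a-\tau^2)v=f .
\end{equation}
Put $\mathcal R=\|v\|+\|f\|$. Then, in $L^2$,
\[
(P^2-1)v=2ih(\mu+\lambda a)v+O(h^2\mathcal R).
\]
Hence $(P-1)v$, $(1-\psi(P))v$ and $((P+1)^{-1}-\frac12)v$ are all
$O(h\mathcal R)$. Since $[\sqrt{-\Delta},a]$ is bounded, we also have
$[(P+1)^{-1},a]=O(h)$. Applying $h^{-1}(P+1)^{-1}$ to the equation gives
\[
(\sqrt{-\Delta}-i\lambda a-\tau)v=O(h\mathcal R).
\]
The operators $W(t)=e^{-it(\sqrt{-\Delta}-i\lambda a)}$ are contractions for
$t\geq0$, so $W(1)v=e^{-i\tau}v+O(h\mathcal R)$. By Egorov's theorem,
$U^{-1}W(1)$ is a pseudodifferential operator with principal symbol
$e^{-\lambda\bar a}$. Thus $W(1)\psi(P)=UA+O(h)$, and
\[
UAv=e^{-i\tau}v+O(h\mathcal R).
\]
We iterate this $N$ times. As $e^{|\mu|N}\leq h^{-\beta/4}$, we find
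\[
\|v\|\leq Ch^{\beta/4}\|v\|+CT h^{1-\beta/2}\mathcal R .
\]
So $\|v\|\leq\|f\|$ for small $h$. By complex conjugation, \eqref{eq:stat}
implies $\|v\|\leq\|f\|$ whenever $|\Im\tau|\leq\beta/8$ and $|\Re\tau|$ is
large.

\emph{Decay of the energy.} The operator
$\mathcal A(u,v)=(v,\Delta u-2\lambda av)$ generates a contraction semigroup
on the energy space $(H^1/\mathbb C)\times L^2$, and has compact resolvent.
It has no eigenvalue on the imaginary axis. For the eigenvalue $0$ this
follows from $\int a>0$, and for the others from \eqref{eq:dissip} and unique
continuation. The equation $(z-\mathcal A)(u,v)=(f_1,f_2)$ reduces to
\eqref{eq:stat} for $u$, with $z=-i\tau$ and $f=f_2+(z+2\lambda a)f_1$. It
follows that, for some $\mu_1\in(0,1)$,
\[
\|(z-\mathcal A)^{-1}\|\leq C\langle z\rangle^2
\qquad\text{for }|\Re z|\leq\mu_1 .
\]
In the formula
\[
e^{t\mathcal A}(1-\mathcal A)^{-4}=\frac1{2\pi i}\int_{\Re z=\mu_1}
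e^{tz}(1-z)^{-4}(z-\mathcal A)^{-1}\,dz,
\]
we can therefore move the contour to $\Re z=-\mu_1$. This gives exponential
decay for $s=4$, and by interpolation with $s=0$ for every $s>0$. As this
holds for all large $\lambda$, Proposition \ref{prop:strength} concludes the
proof.\qed

\subsection{Proof of Corollary \ref{cor:control}}

Choose $\zeta,\cU_1,\cU_2$ as above, except that $\zeta$ is now supported in
$\{b\neq0\}\cap S^*M$. Take $\supp\psi$ so small that $b\neq0$ on the support
of $b_2=\zeta\psi(|\xi|)$, and put $b_1=(1-\zeta)\psi(|\xi|)$. By
ellipticity, $\|A_2u\|\leq C\|\Op_h(b)u\|+Ch\|u\|$.

For $|z|\leq1$ we have $\|A_1+zA_2\|\leq1+Ch$. So the polynomial
$V(z)=(U(A_1+zA_2))^N$ is bounded on the unit disc, uniformly in $h$. By
\eqref{eq:power} and Hadamard's three circles theorem,
$\|V(z_h)\|\leq1/2$ at $z_h=e^{-C_3/T}$, if $C_3$ is a large constant. On the
other hand,
\[
\|U(A_1+z_hA_2)u-e^{-i/h}u\|\leq\frac{C_3}T\|A_2u\|+Ch\|u\|
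+\frac Ch\|(P^2-1)u\|.
\]
Iterating $N\leq2T$ times gives
\[
\|u\|\leq\big(\tfrac12+ChT\big)\|u\|+C\|\Op_h(b)u\|
+\frac{CT}h\|(P^2-1)u\|,
\]
which is the required estimate. Applied to normalized eigenfunctions, it
shows that $\int|b|^2\,d\mu>0$ for every semiclassical measure $\mu$.\qed

\appendix

\section{Horospheres and totally geodesic submanifolds}\label{app}

\subsection{Porosity}

The following is standard; compare \cite{DJ,KM}.

\begin{lem}\label{lem:porous}
If $X\subset B(0,R)$ is avoiding on $[k_0,k_1]$, where $k_0\leq k_1$ and
$k_0\in\mathbb Z$, then $X$ is $(\nu,e^{-k_1})$-porous for some $\nu>0$
depending only on $\Gamma,\cU_1,\cU_2,k_0,R$.
\end{lem}

\begin{proof}
Fix nonempty open sets $\cU_j''\Subset\cU_j$. Every strong unstable leaf is
dense in $S^*M$. By compactness there is $R_0$ such that, for all $y$ and
$k$, the set $\{v(y',k):|y'-y|\leq R_0e^{-k}\}$ meets both sets $\cU_j''$.
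For an integer $k\in[k_0,k_1]$, the ball $B(y,R_0e^{-k})$ thus contains a
point at distance at least $ce^{-k}$ from $X$. Larger balls are dealt with by
decreasing $\nu$, since $X$ is bounded.
\end{proof}

\subsection{Proof of Lemma \ref{lem:dyn}}

Let $G\simeq SO_0(d,1)$ be the group of orientation preserving isometries of
$\HH^d$, and replace $\Gamma$ by $\Gamma\cap G$. Define
$\pi:\Gamma\backslash G\to S^*M$ by letting $g$ act on the downward unit
vector at $o=(0,1)$. Let $P_0$ be the vertical half-plane over the axis
$\R e_1$, and let $H\simeq SO_0(2,1)$ be the standard subgroup preserving it.
It contains the translations $n_u$ by $ue_1$ and the dilations $a_t$ of ratio
$e^{-t}$. We use three theorems.
\begin{itemize}
\item (Ratner \cite{Rat}.) For $x\in\Gamma\backslash G$, the closure
$\overline{xH}$ is an orbit of a closed connected subgroup containing $H$,
and carries an invariant probability measure $\mu_x$. This measure is
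$H$-ergodic, hence $n_u$-ergodic by the Mautner phenomenon.
\item (Shah \cite[Theorem 1.4]{Sha}.) The images under $u\mapsto xn_ua_k$ of
any absolutely continuous probability measure on $\R$ converge to $\mu_x$ as
$k\to+\infty$.
\item (Mozes and Shah \cite[Theorem 1.1]{MS}.) Suppose that $n_u$-invariant
ergodic probability measures $\mu_i$ converge to $\mu$. Then $\supp\mu$ is a
single orbit of the stabilizer of $\mu$, and there are $k_i\to1$ in $G$ with
$\supp\mu_i\subset(\supp\mu)k_i$ for large $i$.
\end{itemize}
We also note that a closed connected subgroup $G'\supset H$ preserves a
totally geodesic subspace $P_{G'}\supset P_0$, and is transitive on its unit
tangent bundle. Indeed, as an $\mathfrak h$-module,
\[
\mathfrak{so}(d,1)=\mathfrak h\oplus(\R^{2,1}\otimes\R^{d-2})
\oplus\mathfrak{so}(d-2).
\]
So the Lie algebra of $G'$ meets the middle summand in $\R^{2,1}\otimes V$
for some subspace $V$. It then contains $\mathfrak{so}(\R^{2,1}\oplus V)$ and
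preserves $\R^{2,1}\oplus V$.

\smallskip
\emph{The family $\cS$.} Call a totally geodesic subspace $P\subset\HH^d$
\emph{closed} if $2\leq\dim P<d$ and its stabilizer in $\Gamma$ acts
cocompactly on it. There are countably many closed subspaces, since each is
determined by its finitely generated stabilizer. For $j=1,2$, let
\[
Z_j=\{x\in\Gamma\backslash G:\ \pi(xH)\cap\cU_j=\emptyset\},
\]
which is a compact set. We claim that there are finitely many $\Gamma$-orbits
of closed subspaces such that, whenever $\Gamma g\in Z_j$, the plane $gP_0$
lies in a member of one of them.

Suppose not. Enumerate the orbits, and choose $x_i=\Gamma g_i\in Z_j$ such
that $g_iP_0$ lies in no member of the first $i$ orbits. Along a subsequence,
$\mu_{x_i}$ converges to an $H$-invariant measure $\mu$ supported in $Z_j$.
Let $G'\supset H$ be the identity component of its stabilizer. Then
$\supp\mu$ is a finite union of compact $G'$-orbits. Along a further
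subsequence, $x_iH\subset\Gamma gG'k_i$ for one of them, with $k_i\to1$. The
subspace $gP_{G'}$ is proper because $\pi(\Gamma gG')$ misses $\cU_j$, so it
is closed. By connectedness, $g_iH\subset\gamma_igG'k_i$ for some
$\gamma_i\in\Gamma$. Thus the plane $g_iP_0=g_iH\cdot o$ stays at bounded
distance from $\gamma_igP_{G'}$, and is therefore contained in it. This is a
contradiction for large $i$.

Let $\cS$ consist of the boundaries of the subspaces given by the claim, for
$j=1$ and $j=2$.

\smallskip
\emph{Proof of (i).} A sphere of radius at least $r/A$ which meets $B(y,Ar)$
bounds a subspace passing within a distance $C(A)$ of $(y,r)\in\HH^d$. Our
family of subspaces is locally finite and invariant under the cocompact group
$\Gamma$. The number of its members meeting a hyperbolic ball of given radius
is therefore bounded. This bound is invariant under isometries.

\smallskip
\emph{Proof of (ii).} Suppose that the assertion fails for some $\eta,\ell$.
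Then we have counterexamples $t_i,Y_i,y_i,\omega_i$ with $\theta_0=1/i$ and
$J=i$. Let $I_i\subset[-3,3]$ be the corresponding sets of parameters $u$,
each of measure greater than $\eta$. Let $g_i\in G$ be a similarity of ratio
$e^{-t_i}$ which maps $ue_1$ to $y_i+ue^{-t_i}\omega_i$. (If $n=1$, we may
assume $\omega_i=1$.)

Pass to a subsequence so that $\gamma_ig_i\to g$ for some
$\gamma_i\in\Gamma$, and so that for each $k\geq0$ the set avoided by $Y_i$
at time $t_i+k$ is eventually a fixed set $\cU_{w_k}$. The set
$I=\limsup I_i$ has measure at least $\eta$. Since the $\cU_j$ are open,
\[
\pi(\Gamma gn_ua_k)\notin\cU_{w_k}\qquad\text{for all }u\in I
\text{ and all integers }k\geq0 .
\]
Some value $j$ is taken by infinitely many $w_k$. By Shah's theorem, the
measure $\mu_{\Gamma g}$ gives no mass to $\pi^{-1}(\cU_j)$, so
$\Gamma g\in Z_j$. Hence $g^{-1}S$ contains the line $\R e_1$ for some
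$S\in\cS$.

The spheres $S_i=\gamma_i^{-1}S$ belong to $\cS$, and $g_i^{-1}S_i$ converges
to $g^{-1}S$, which passes through $0$ and $\infty$. So the distance from $0$
to $g_i^{-1}S_i$ tends to zero, while its radius tends to infinity. Applying
$g_i$, we find that $y_i\in\cB_{t_i}^\ell$ for large $i$, a
contradiction.\qed

\end{document}
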